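\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{red}[prop]{Reduction}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Col}{Col}
\newcommand{\BC}{\mathbf{C}}
\newcommand{\BD}{\mathbb{D}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BT}{\mathbb{T}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\Fa}{\mathfrak{a}}
\newcommand{\Fd}{\mathfrak{d}}
\newcommand{\Fm}{\mathfrak{m}}
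\newcommand{\Fn}{\mathfrak{n}}
\newcommand{\Fu}{\mathfrak{u}}
\newcommand{\Finf}{F_\infty}
\newcommand{\hh}{\hat h}
\newcommand{\tY}{\widetilde Y}
\newcommand{\an}{\mathrm{an}}

\begin{document}

\title{Small Points and Monodromy of Drinfeld modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Denis's analogue of Lehmer's conjecture, with exponent $1+\varepsilon$, for every Drinfeld module of generic characteristic which cannot be defined over a global field. No condition is imposed on the rank or on the reduction. When the rank over the endomorphism ring is at least $3$, only a power of the logarithm of the degree is lost.
\end{abstract}

\maketitle

\section{Introduction}

Let $\alpha$ be a non-zero algebraic number of degree $D$, not a root of unity. How small can its height be? Lehmer's problem asks for a lower bound $c/D$, and Dobrowolski \cite{Dob} showed that
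\[
h(\alpha)\geq \frac{c}{D}\left(\frac{\log\log 3D}{\log 3D}\right)^3.
\]
Bounds of the form $D^{-1-\varepsilon}$ were found by Laurent \cite{Lau} for elliptic curves with complex multiplication, and by Mello \cite{Mel} for elliptic curves with a supersingular prime. Each of these proofs needs an endomorphism which lifts a Frobenius map.

Now take a Drinfeld module $\phi$ over a finitely generated field $K$, with canonical height $\hh$. A conjecture of Denis \cite{Den}, stated in this generality by Ghioca \cite[Conj.~1.1]{Ghi}, predicts that
\begin{equation}\label{denis}
\hh(\alpha)\geq c(\phi)/D
\end{equation}
for all non-torsion points $\alpha$ of degree $D$ over $K$. Bounds of Dobrowolski's type are due to Denis for the Carlitz module, and to Demangos \cite{Dem} and Bosser--Galateau \cite{BG} for other modules with lifts of Frobenius. Without such lifts one has the polynomial bounds of \cite{Ghi} and \cite{BG}.

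This article treats the modules of generic characteristic with \emph{transcendental moduli}, meaning those which do not descend to a global field. For all of them we prove
\begin{equation}\label{ours}
\hh(\alpha)\geq c(\phi,\varepsilon)\,D^{-1-\varepsilon}.
\end{equation}
The exponent $1$ is optimal. We do not reach (\ref{denis}) itself, and the method does not apply to modules over global fields.

Monodromy takes the place of Frobenius. At an infinite place, most conjugates of a small point lie near the torus spanned by the periods, and their distribution is almost invariant under the analytic monodromy group. If this group is arithmetic, a spectral gap shows that the distribution is also almost invariant under certain diagonal matrices, hence under multiplication by many primes. The multiples of $\alpha$ then cluster more than the product formula allows. Breuer and Pink asked whether such monodromy groups are arithmetic \cite[Question 1.2]{BP}, and we include a proof of this in the setting we need.

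Section \ref{sec:heights} introduces the heights and Section \ref{sec:main} states the result. In Section \ref{sec:lattices} we relate small points to period lattices. The monodromy is studied at a cusp in Section \ref{sec:cusp} and globally in Section \ref{sec:arith}. Section \ref{sec:proof} completes the proof.

\section{Heights of points}\label{sec:heights}

\subsection{Places}
Let $F$ be a global field of characteristic $p$, let $\infty$ be a place of $F$, and let $A$ be the ring of functions regular away from $\infty$. The absolute value of $\Finf$ is normalized by $|a|=\#A/aA$. Vectors and matrices carry the maximum norm. We write $\tau$ for the $p$-th power map.

Let $K/F$ be finitely generated, with a normal projective model $\CX$ over $\BF_p$. The set $M_K$ of places consists of the prime divisors of $\CX$. We put $\log|x|_v=-\deg(v)\ord_v(x)$, so that the product formula holds, and we extend each $|\cdot|_v$ to $\bar K$. If $Z$ is the set of $K$-conjugates of $\alpha\in\bar K$, then
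\[
h(\alpha)=\frac1{\#Z}\sum_{v\in M_K}\sum_{x\in Z}\log^+|x|_v .
\]
Another polarized model changes $h$ by a bounded factor, since both polarizations are nef and big on a common model. So does a finite extension of $K$.

\subsection{The canonical height}
Let $\phi$ be a Drinfeld $A$-module of rank $r$ over $K$, of generic characteristic. Fix a non-constant $t\in A$. After a finite extension and an isomorphism, $\phi_t$ is monic. Set
\[
\lambda_v(x)=\lim_{n\to\infty}|t|^{-rn}\log^+|\phi_{t^n}(x)|_v,\qquad
g_v(x,y)=\lambda_v(x)+\lambda_v(y)-\log|x-y|_v .
\]
The canonical height $\hh$ is defined like $h$, with $\lambda_v$ in place of $\log^+|\cdot|_v$. We have $\hh=h+O(1)$ and $\hh\circ\phi_a=|a|^r\hh$. Implied constants never depend on the points under consideration.

\begin{lem}\label{energy}
Let $Z\subset\bar K$ be a set of $N$ points of canonical height at most $H$, stable under conjugation. For every $S\subset M_K$,
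\[
\sum_{v\in S}\ \sum_{x\neq y\in Z}g_v(x,y)\leq 2N^2H+O(N\log N).
\]
\end{lem}

\begin{proof}
For $S=M_K$ the sum is at most $2N^2H$, by the product formula. We have $g_v\geq0$ when $\phi_t$ is $v$-integral. At each of the finitely many other places, the inner sum is at least $-c_vN\log N$ by Baker's theorem \cite[Thm.~1.1]{Bak}.
\end{proof}

Call a prime of $A$ \emph{exceptional} for $\alpha$ if one of its powers kills the difference of two distinct conjugates of $\alpha$. The next lemma is modelled on \cite{Dob}.

\begin{lem}\label{drop}
A non-torsion point $\alpha$ with $D$ conjugates has at most $\log_2D$ exceptional primes. If $\ell,\ell'$ generate distinct primes, then $\phi_\ell(\alpha)$ and $\phi_{\ell'}(\alpha)$ are not conjugate.
\end{lem}

\begin{proof}
Given $j$ exceptional primes, choose self-maps $\sigma_i$ of the set of conjugates such that $\sigma_ix-x$ is always non-zero and killed by a power of the $i$-th prime. The $2^j$ points $\sigma_j^{\epsilon_j}\cdots\sigma_1^{\epsilon_1}\alpha$, with $\epsilon_i\in\{0,1\}$, are distinct. Next, suppose that $\sigma\phi_\ell(\alpha)=\phi_{\ell'}(\alpha)$ and choose $n\geq1$ with $\sigma^n\alpha=\alpha$. Then $\ell^n-\ell'^n$ kills $\alpha$.
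\end{proof}

\section{Main result}\label{sec:main}

We say that $\phi$ has \emph{transcendental moduli} if it is not isomorphic over $\bar K$ to a module defined over $\bar F$.

\begin{thm}\label{main}
Suppose that $\phi$ has transcendental moduli, and put $r'=r/\operatorname{rank}_A\End_{\bar K}(\phi)$. Then $r'\geq2$, and there are $c,\kappa>0$ such that every non-torsion $\alpha\in\bar K$ of degree $D$ over $K$ satisfies the following.
\begin{enumerate}
\item[1.] If $r'\geq3$, then
\[
\hh(\alpha)\geq c\,D^{-1}(\log 3D)^{-\kappa}.
\]
\item[2.] If $r'=2$, then
\[
\hh(\alpha)\geq c\,D^{-1}(\log 3D)^{-\kappa\sqrt{\log 3D}}.
\]
\end{enumerate}
In particular (\ref{ours}) holds for every $\varepsilon>0$.
\end{thm}

Part 1 is the substance of the theorem. In Part 2 there are supersingular specializations, and we adapt Mello's congruence \cite{Mel}.

\begin{rem}
If $\phi_a(\alpha)$ is a fixed non-torsion point, then $D\ll|a|^r$ and $\hh(\alpha)\ll|a|^{-r}$. So the exponent of $D$ cannot be improved.
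\end{rem}

The module $\phi$ is isogenous to one whose endomorphism ring $A'$ is a maximal order, and which is then a Drinfeld $A'$-module of rank $r'$, see \cite[\S4.7]{Goss}. An isogeny multiplies $\hh$ by its degree, and replacing $A$ by $A'$ does not change $\hh$. Modules of rank one are defined over $\bar F$. This justifies the following.

\begin{red}
{\it From now on $\phi$ has transcendental moduli, $\End_{\bar K}(\phi)=A$ and $r\geq2$. We are free to enlarge $K$ by a finite extension and to apply an isogeny.}
\end{red}

\section{Lattices and small points}\label{sec:lattices}

\subsection{The period covering}
Some coefficient $s_1$ of $\phi_t$ is transcendental over $F$. Complete $t,s_1$ to a transcendence basis $t,s_1,\ldots,s_m$ of $K/\BF_p$, and take for $\CX$ the normalization of $(\BP^1)^{m+1}$ in $K$. Let $k\supset F$ be the algebraic closure of $\BF_p(t,s_2,\ldots,s_m)$ in $K$. Enlarging $K$, we have $K=k(B)$ for a smooth, projective, geometrically connected curve $B$. The poles of the coefficients of $\phi_t$ on $B$ are the \emph{cusps}. There is at least one, and their complement is denoted by $Y$.

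Fix $v_0\in M_K$ above the divisor $t=\infty$, and rescale it so that it extends the absolute value of $\Finf$. Let $\BC$ be a completed algebraic closure of the completion of $k$ at $v_0$. Analytic spaces are Berkovich spaces over $\BC$.

Enlarging $K$ again, we give $\phi$ a fine level structure. By Drinfeld's uniformization \cite{Dr1}, $Y^\an$ maps to a quotient $\Gamma\backslash\Omega^r$ of the period domain. After an isogeny, followed by the same normalizations, the period lattices are free and $\Gamma\subset\SL_r(A)$. Let $\tY$ be a connected component of the pull-back of $\Omega^r$ to $Y^\an$. Its stabilizer $\Delta\subset\Gamma$ is the \emph{monodromy group}. It acts properly on $\tY$ with quotient $Y^\an$, and locally on $Y^\an$ the covering is a disjoint union of finite \'etale ones. We write $\Gamma_n(\Fn)$ for the principal congruence subgroup of $\SL_n(A)$ of level $\Fn$.

\begin{thm}\label{arith}
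If $r\geq3$, then $\Delta\supset\Gamma_r(\Fn)$ for some non-zero ideal $\Fn$.
\end{thm}

This is proved in Sections \ref{sec:cusp} and \ref{sec:arith}.

For $y\in\Finf^r$ there is an analytic function $z_y$ on $\tY$, linear in $y$ and invertible for $y\neq0$, such that the $z_y(b)$ with $y\in A^r$ form the kernel of the exponential $\exp_b$ of $\phi$ at $b$. These functions satisfy $z_{\gamma y}\circ\gamma=z_y$ for $\gamma\in\Delta$. Put
\[
\|y\|_b=|z_y(b)|,\qquad \BT=\Finf^r/A^r,\qquad e_b(y)=\exp_b(z_y(b))\quad(y\in\BT).
\]
Let $\lambda_b$ be the local height for the absolute value $b$. Normalize Haar measure so that $\BT$ has volume $1$, and let $n_b(\rho)$ be the volume of $\{y\in\Finf^r:\|y\|_b\leq\rho\}$. As $n_b(|t|\rho)=|t|^rn_b(\rho)$, we have, uniformly in $b$,
\[
N_b(\delta):=\int_0^\delta n_b(\rho)\frac{d\rho}{\rho}\asymp n_b(1)\,\delta^r .
\]
A non-zero differential of $F$ defines a character $\chi$ of $\Finf$, for which the annihilator of $A$ is a fractional ideal $\Fd$. The characters of $\BT$ are $y\mapsto\chi(\xi\cdot y)$ with $\xi\in\Fd^r$. We let $\Delta$ act by the contragredient action on $W=\Fd^r\otimes F$, and we write $\|\xi\|_b$ for the dual norm.

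\begin{lem}\label{fourier}
\begin{enumerate}
\item[1.] We have $\lambda_b(\exp_bz)=N_b(\delta)$, where $\delta=\min_{y\in\Finf^r}|z-z_y(b)|$.
\item[2.] For $0\neq\xi\in\Fd^r$, the function
\[
P_\xi(b)=-\int_\BT\log|e_b(y)|\,\chi(\xi\cdot y)\,dy
\]
is harmonic on $\tY$. It satisfies $P_{\gamma\xi}(\gamma b)=P_\xi(b)$ and $P_\xi(b)\asymp n_b(1)\|\xi\|_b^{-r}$.
\end{enumerate}
\end{lem}

\begin{proof}
The product expansion of $\exp_b$ gives, with $c_b$ independent of $z$,
\begin{equation}\label{jensen}
\log|\exp_bz|=c_b+\int_0^\infty\Big(n_b(\rho)-\#\{l\in A^r:|z-z_l(b)|\leq\rho\}\Big)\frac{d\rho}\rho .
\end{equation}
Replace $z$ by $z-z_y(b)$ and average over $\BT$. With $x=\exp_bz$ this yields $\int_\BT\log|x-e_b(y)|\,dy=c_b+N_b(\delta)$. The left side equals $\log|x|$ for large $x$, and it is multiplied by $|t|^r$ under $\phi_t$. So it is $\lambda_b(x)$, and $x=0$ shows that $c_b=0$.

Taking Fourier coefficients in (\ref{jensen}) gives $P_\xi(b)=N_b(\rho_\xi)$, where $\rho_\xi\asymp\|\xi\|_b^{-1}$ is the least norm of a vector $y$ with $\chi(\xi\cdot y)\neq1$. Finally, $P_\xi$ is a locally uniform limit of real linear combinations of logarithms of absolute values of invertible functions, so it is harmonic \cite[\S3.1]{Thu}.
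\end{proof}

\subsection{Small points}
Fix $b_0\in\tY$ above $v_0$. It is not a classical point. In this subsection $|\cdot|$ is the absolute value on $\bar K$ given by $b_0$.

\begin{lem}\label{pairs}
For $Z$ as in Lemma \ref{energy} and $0<\rho\leq1$,
\[
N^{-2}\,\#\{(x,y)\in Z^2:|x-y|\leq\rho\}\ll N^{-1}\log 2N+H+\rho^r .
\]
\end{lem}

\begin{proof}
We may assume that $\rho$ is small. Take $\rho'\in[2\rho,3\rho]$ in the value group. Move each $x$ to a point $x'$ with $|x-x'|\leq\rho'$, so that $|x'-y'|=\max(|x-y|,\rho')$ for $x\neq y$. Then $\lambda_{b_0}(x')\leq\lambda_{b_0}(x)+O(\rho^r)$ by Lemma \ref{fourier}. So the number of close pairs with $x\neq y$ is
\[
\ll\sum_{x\neq y}\big(g_{v_0}(x,y)-g_{v_0}(x',y')\big)+O(N^2\rho^r).
\]
Apply Lemma \ref{energy} to the points $x$, and Baker's theorem to the points $x'$.
\end{proof}

For each conjugate $x$ of $\alpha$, choose $\beta(x)\in\BT$ minimizing $|x-e_{b_0}(\beta(x))|$. Let $\mu_\alpha$ be the average of the Dirac masses at the $\beta(x)$. For $R\geq1$, consider the finite group
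\[
\CB_R=\{\xi\in\Fd^r:|\xi|\leq R\}.
\]
The cosets of its annihilator in $\BT$ are the \emph{$R$-cells}. They are balls of radius $\asymp1/R$. For a signed measure $\nu$, let $\|\nu\|_R$ be the sum of $|\nu(C)|$ over all $R$-cells $C$. For a non-zero matrix $g$ over $A$, the push-forward satisfies
\begin{equation}\label{push}
\|g\nu\|_R\leq\|\nu\|_{|g|R}.
\end{equation}

\begin{lem}[Almost invariance]\label{invariance}
For each $\gamma\in\Delta$ we have $\|\gamma\mu_\alpha-\mu_\alpha\|_R\ll_\gamma R^r\hh(\alpha)$.
\end{lem}

\begin{proof}
Join $b_0$ to $\gamma b_0$ by a path $I$ of non-classical points. Its image in $Y^\an$ is traced along finitely many arcs of finite length, and we use this length as parameter. Let $x_1,\ldots,x_D$ be the roots, with multiplicity, of the minimal polynomial of $\alpha$. They are functions on a normal covering $B'\to B_\BC$ of some degree $n$. Lift $I$ to $\tY\times_BB'$, and put $u_i(b)=\lambda_b(x_i)$ along the lift. We claim that, for $\epsilon>0$,
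\begin{equation}\label{weak}
\#\{i:\max_Iu_i>4\epsilon\}\ll D\hh(\alpha)/\epsilon .
\end{equation}

Since $\sum_iu_i(b_0)\ll D\hh(\alpha)$, we need only count those $i$ with $u_i(b_0)\leq\epsilon$. Let $f_i=\phi_a(x_i)$. As $|a|\to\infty$, the functions $u_{i,a}=|a|^{-r}\log^+|f_i|$ tend to $u_i$ uniformly on $I$. The places of $K/k$ belong to $M_K$, and their degrees over $k$ are $\ll\deg v$. Hence $\sum_i\deg f_i\ll nD(|a|^r\hh(\alpha)+1)$.

By the slope formula \cite{BPR}, the absolute slopes of $\log|f_i|$ along a generic level set in $B'^{\,\an}$ add up to $\deg f_i$. So the integral of the squared slope of $u_{i,a}$ over $\{2\epsilon\leq u_{i,a}\leq3\epsilon\}$ is $\epsilon|a|^{-r}\deg f_i$. On an arc of local degree $j$, this integral is $j$ times the one computed with the length of $Y^\an$. The local degrees in a fibre add up to $n$, and the automorphisms of $B'/B_\BC$ permute the $f_i$. Therefore
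\[
\sum_i\int_{I\cap\{2\epsilon\leq u_{i,a}\leq3\epsilon\}}(u_{i,a}')^2\ll\epsilon D\big(\hh(\alpha)+|a|^{-r}\big).
\]
For large $|a|$, each index that we are counting contributes $\gg\epsilon^2$, by Cauchy--Schwarz. This proves (\ref{weak}).

Take $\epsilon=cR^{-r}$ with $c$ small. If $\max_Iu_i\leq4\epsilon$, then by Lemma \ref{fourier} the root $x_i$ stays within $O(c^{1/r}/R)$ of $e_b(\BT)$. Along $I$, the quantity $|e_b(y)|$ is comparable to the distance from $y$ to $0$. So the $R$-cell of a nearest point is well defined and locally constant, hence constant. At the end point $\gamma b_0$, the points $\gamma\beta(x)$ are nearest points for the roots, in some order. The lemma follows.
\end{proof}

\section{Monodromy at a cusp}\label{sec:cusp}

Enlarging $K$ replaces $\Delta$ by a subgroup of finite index, so we may do this in proving Theorem \ref{arith}. We may thus assume the following at each cusp. It is $k$-rational, with parameter $\varpi$. After conjugation by an element of $K^*$, the module $\phi$ reduces to a Drinfeld module $\bar\psi$ of rank $d$, where $0<d<r$ and $\bar\psi_t$ is monic. We use this conjugate throughout the section. Doing so multiplies all $z_y$ by one function, and does not change $P_\xi$.

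By Tate uniformization \cite[Props.~5.2 and 7.2]{Dr1}, there is a unique pair consisting of a Drinfeld module $\psi$ of rank $d$ over $k[[\varpi]]$ and a series $u=1+\sum_{i\geq1}u_i\tau^i$, with $u_i\in\varpi k[[\varpi]]$ tending to $0$, such that $u\psi_a=\phi_au$. The series $u$ is $\varpi$-adically entire. Its kernel $\Lambda$ is a discrete $\psi$-module of rank $s=r-d$, whose non-zero elements have poles. We may assume that $\Lambda\subset k((\varpi))$. Fix independent elements $q_1,\ldots,q_s\in\Lambda$. Let $E\subset\BC$ be a finite separable extension of the completion of $k$ which contains the periods of $\bar\psi$.

\subsection{The shape of the lattice}

\begin{lem}\label{shape}
On a small closed disc $\BD$ around the cusp, $\psi$ and $u$ converge and the $q_i$ are meromorphic. Let $\CN\subset\tY$ be a component of the preimage of $\BD^*=\BD\smallsetminus\{0\}$. On $\CN$ the periods of $\psi$ form a fixed submodule $T\subset A^r$ of rank $d$, and there are periods $z_i$ of $\phi$ with $\exp_\psi(z_i)=q_i$. For $b\in\CN$, the norm $\|\cdot\|_b$ on $T_\infty=T\otimes\Finf$ is independent of $b$, and the quotient norm on $\Finf^r/T_\infty$ is $\asymp\sigma(b)|\cdot|$, where
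\[
\sigma(b)=\big(-\log|\varpi(b)|\big)^{1/d}.
\]
\end{lem}

\begin{proof}
By the implicit function theorem, each period of $\bar\psi$ extends uniquely, hence $A$-linearly, to a convergent root of $\exp_\phi$. On a small disc these roots form a family $T$ of lattices with constant norm. Let $\psi'$ be its Drinfeld module. Then $\exp_\phi=u'\circ\exp_{\psi'}$, where $u'=\sum\varpi^nf_n(x)$ with $f_n$ entire and $f_0=x$. If $f_0,\ldots,f_{n-1}$ are polynomials, then so is $f_n\circ\bar\psi_t-tf_n$, because $u'\psi'_t=\phi_tu'$. So $f_n$ has polynomial growth and is a polynomial. By uniqueness, $u'=u$ and $\psi'=\psi$.

If $q^-$ is the polar part of $q\in\Lambda$, then $u(q^-)$ converges on $\BD^*$. The power series $q-q^-$ solves $u(x)=-u(q^-)$, so it converges near $0$ by the implicit function theorem. After shrinking $\BD$, any $\psi$-logarithm $z_i$ of $q_i$ is a period of $\phi$. This identifies $\Finf^r/T_\infty$ with $\Lambda\otimes\Finf$.

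By (\ref{jensen}) for $\psi$, the quotient norm of a given non-zero $q\in\Lambda$ is $\asymp(\log|q(b)|)^{1/d}\asymp\sigma(b)|\ord q|^{1/d}$ once $|\varpi(b)|$ is small, with constants independent of $q$. As $\Lambda$ is discrete, $|\ord q|^{1/d}$ extends to a norm. Two norms which are comparable on a basis, and on a sufficiently fine finite set of directions, are comparable everywhere. This gives the last assertion.
\end{proof}

Let $V\subset W$ be the annihilator of $T$. We have $n_b(1)\asymp\sigma(b)^{-s}$ on $\CN$. So, for $b\in\CN$ and $0\neq\xi\in\Fd^r$,
\begin{equation}\label{Pcusp}
P_\xi(b)\asymp\sigma(b)^d|\xi|^{-r}\quad\text{if }\xi\in V,\qquad
P_\xi(b)\ll\sigma(b)^{-s}\quad\text{if }\xi\notin V.
\end{equation}

\subsection{The local monodromy group}
The stabilizer $U\subset\Delta$ of $\CN$ fixes $T$ and translates each $z_i$ by an element of $T$. Writing $T_F=T\otimes F$, we view it additively:
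\[
U\subset T^s\subset T_F^s=\Hom(F^r/T_F,T_F).
\]
Let $F'=\End_{\bar k}(\bar\psi)\otimes F$. This field acts on $T_F$ and has only one place above $\infty$.

\begin{prop}\label{local}
The group $U$ is commensurable with $\Fu\cap T^s$ for an $F$-subspace $\Fu\subset T_F^s$. This subspace is stable under $\End_{F'}(T_F)$, and $\Fu y=T_F$ for every non-zero $y\in F^r/T_F$.
\end{prop}

We describe the characters of $U$ by Artin--Schreier theory, as in Poonen's duality \cite{Poo} and the local Kummer theory of Mornev and Pink \cite{MP}. We then differentiate a relation between highly divisible points, an idea familiar from \cite{BV}.

\begin{proof}
\emph{Step 1: an algebraic condition.} Let $T^\vee=\Hom(T,\BF_p)$, a compact $A$-module. For $\omega\in T^\vee$ there is a unique pair $(f_\omega,\zeta_\omega)$, consisting of an additive entire function over $\BD$ and a function on $\BD$, such that
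\[
f_\omega|_T=\omega,\qquad f_\omega^p-f_\omega=\zeta_\omega\exp_\psi .
\]
Indeed, for $\omega\neq0$ we may take $f_\omega=\exp_{\ker\omega}/\exp_{\ker\omega}(l)$, where $\omega(l)=1$. Uniqueness holds because $g^p-g=\zeta x$ has no entire solution $g(x)$ for $\zeta\neq0$. So $\omega\mapsto\zeta_\omega$ is additive. It is continuous, since $|\zeta_\omega|\leq1/|l|$ for the shortest such $l$. Write $\psi_t=\sum_{i\leq n}g_i\tau^i$ and $Q=p^n=|t|^d$. The difference $f_\omega(tz)-f_{t\omega}(z)$ is a polynomial $g$ in $x=\exp_\psi z$, with $g^p-g=\zeta_\omega\psi_t(x)-\zeta_{t\omega}x$. Hence
\begin{equation}\label{adjoint}
\zeta_{t\omega}^Q=\sum_{i\leq n}(g_i\zeta_\omega)^{p^{n-i}}.
\end{equation}
Put $\bar\zeta_\omega=\zeta_\omega(0)\in E$. At $\varpi=0$, equation (\ref{adjoint}) reads $\bar\zeta_{t\omega}^Q=G(\bar\zeta_\omega)$, with $G\in1+k[\tau]\tau$.

Let $\CK$ be the group of $\omega=(\omega_i)\in(T^\vee)^s$ for which $\sum\zeta_{\omega_i}q_i$ has the form $f^p-f$ with $f\in\BC((\varpi))$. If $\omega$ kills $U$, then $f=\sum f_{\omega_i}(z_i)$ descends to $\BD^*$. Its equation shows that it is meromorphic, so $\omega\in\CK$. Conversely, if $\omega\in\CK$ is small, then the regular part of $\sum\zeta_{\omega_i}q_i$ has norm less than $1$. The equation then splits over $\BD^*$, and $\omega$ kills $U$. Thus $U^\perp$ is open in $\CK$, and $U$ is commensurable with $\CK^\perp$.

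A series $\sum a_j\varpi^j$ has the form $f^p-f$ if and only if $\sum_i(a_{-jp^i})^{p^{-i}}=0$ for all $j>0$ prime to $p$. Replace $t$ by a power, so that $Q$ exceeds the pole orders of the $q_i$. Modulo $\varpi^Q$, the left side of (\ref{adjoint}) is $G(\bar\zeta_\omega)$. As $g_n$ is a unit, this determines $\zeta_\omega\bmod\varpi^Q$ as an additive polynomial in $\bar\zeta_\omega$. So there is a matrix $\Theta$ over $k[\tau]$ with
\[
\CK=\{\omega\in(T^\vee)^s:\Theta(\bar\zeta_\omega)=0\}.
\]

\emph{Step 2: a coordinate in which $t^{-1}$ is a Frobenius.} Let $f^{(j)}$ denote the series $f$ with its coefficients raised to the power $Q^j$. The equation $w=w^{(1)}G$, for $w=1+\sum w_j\tau^j$, amounts to
\[
w_j-w_j^Q=\sum_{i<j}w_i^QG_{j-i}^{p^i}.
\]
It has a solution whose coefficients generate a separable algebraic extension $k_1/k$. By induction $\log^+|w_j|\ll p^j$, so $w$ converges near $0$. For small $\omega$,
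\begin{equation}\label{bottcher}
w(\bar\zeta_\omega)=w(\bar\zeta_{t\omega})^Q .
\end{equation}
The adjoint series $w^*=\sum\tau^{-j}w_j$ satisfies $\bar\psi_tw^*=w^*\tau^n$. Let $\varsigma$ be an element of the Weil group of $k$, acting on $\bar\BF_p$ as $\tau^{\deg\varsigma}$. The Sato--Tate representation sends it to $\varsigma(w^*)\tau^{\deg\varsigma}(w^*)^{-1}$. Zywina \cite{Zyw} proved that its image is commensurable with the unit group of the centralizer of $\End_{\bar k}(\bar\psi)$ in $\bar k((\tau^{-1}))$. So the image contains $\bar\psi_{t^j}$ for some $j\geq1$. The corresponding $\varsigma$ has degree $nj$ and fixes $w$. Hence the field
\[
\BF=k_1\cap\bar\BF_p=\bigcap_mk_1^{p^m}
\]
is contained in $\BF_{Q^j}$. Replacing $t$ by $t^j$, we assume that $\BF\subset\BF_Q$.

\emph{Step 3: $\CK$ is locally stable under $t$.} We have $w=w^{(m)}G_m$, where $G_m\in k[\tau]$ and $G_m(\bar\zeta_\omega)=\bar\zeta_{t^m\omega}^{Q^m}$. Let $\partial$ be a $k^{Q^m}$-linear endomorphism of $k$. Both $k_1/k$ and $E/k$ are separable, the latter because $v_0|_k$ is divisorial. So $\partial$ extends $k_1^{Q^m}$-linearly to $k_1$, and $E^{Q^m}$-linearly and continuously to $kE^{Q^m}$. We let it act on the coefficients of series. Put $\Xi=\Theta w^{-1}$. Then
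\[
\partial(\Theta G_m^{-1})=(\partial\Xi)\,w^{(m)},
\]
so $\partial\Xi$ converges near $0$. For small $\omega\in\CK$, apply $\partial$ to the relation $\Theta G_m^{-1}(\bar\zeta_{t^m\omega}^{Q^m})=0$. We obtain $(\partial\Xi)(w(\bar\zeta_\omega))=0$.

Let $M$ be the left $\BC((\tau))$-span of the rows of all the $\partial\Xi$, for all $m$. Let $M_0$ be the span of the rows of the $\varphi(\Xi)$, where $\varphi$ runs over the $\BF$-linear maps $k_1\to\BF$. Finitely many elements of $k_1$ which are independent over $\BF$ remain so over $k_1^{Q^m}$ for large $m$. So, modulo any power of $\tau$, each generator of one space is a $k_1$-linear combination of generators of the other. Subspaces of $\BC((\tau))^s$ are closed, hence $M=M_0$.

The convergent series form a skew subfield of $\BC((\tau))$. So bases chosen from the two families of generators are related by convergent matrices. It follows that a small $\omega$ lies in $\CK$ if and only if $w(\bar\zeta_\omega)$ is killed by a certain matrix over $\BF[[\tau]]$. This matrix commutes with $\tau^n$. By (\ref{bottcher}), $t\omega\in\CK$ for all small $\omega\in\CK$.

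\emph{Step 4: conclusion.} Each condition $t^i\omega\in\CK$ is Zariski closed in $\bar\zeta_\omega$. So $\CK_0=\bigcap_{i\geq0}t^{-i}\CK$ is a finite intersection, and it is open in $\CK$ by Step 3. Thus $U$ is commensurable with the $\BF_p[t]$-module $\CK_0^\perp$. Let $\Fu$ be its $\BF_p(t)$-span.

The Galois group of $\bar k((\varpi))$ acts on the $t$-power division points of $(q_1,\ldots,q_s)$ through a subgroup $J$ of $T_t(\bar\psi)^s$, where $T_t$ denotes the $t$-adic Tate module. If $t^j\omega=0$, then $f_{\omega_i}(z)$ is a polynomial in $\exp_\psi(z/t^j)$. So such an $\omega$ lies in $\CK$ exactly when it kills $J$. Hence $J$ is commensurable with a lattice in $\Fu\otimes\BF_p((t))$.

Now $J$ is stable under the Galois group of $k$. By Pink's theorem \cite{Pink}, the image of the latter on $T_t(\bar\psi)$ contains an open subgroup of the centralizer of $\End_{\bar k}(\bar\psi)$. So $\Fu$ is stable under $\End_{F'}(T_F)$, and in particular under $F$. For $0\neq q\in\Lambda$, the space $\Fu q$ is therefore $0$ or $T_F$. It is not $0$, since the $t^j$-division points of $q$ have order $Q^{-j}\ord q$, and so have unbounded ramification.
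\end{proof}

\section{Arithmeticity}\label{sec:arith}

Let $r\geq3$. As in \cite{BP}, the closure of $\Delta$ in $\GL_r(A_{\mathfrak p})$ is the geometric monodromy group of the $\mathfrak p$-adic Tate module. It is normal in the Galois image of $K$, which is open by \cite{Pink}. So the Zariski closure of $\Delta$ is normal in $\GL_r$. It contains $U$, hence it is $\SL_r$.

\subsection{Unipotent subgroups}
Here $W$ is any finite-dimensional $F$-vector space and $\Delta\subset\SL(W)$ is Zariski dense. As in the arithmeticity criteria of Venkataramana \cite{Ven}, our aim is to find elementary matrices in $\Delta$.

For a subspace $V$, let $\Fa(V)$ be the set of $N\in\Hom(W/V,V)$ such that $1+aN\in\Delta$ for all $a$ in a subgroup of finite index of $A$. It is an $F$-vector space. We call $V$ \emph{parabolic} if $0\neq V\neq W$ and $\Fa(V)\xi=V$ for every $\xi\notin V$. In that case $\dim\Fa(V)\geq\dim V$. Moreover $V^\perp$ is parabolic in the dual space, and $\Fa(V^\perp)$ consists of the transposes of the elements of $\Fa(V)$.

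Suppose that $N\in\Fa(V)$ and $NV'\subset V'$. Expanding $(1+aN)M(1-aN)$ in powers of $a$ gives
\begin{equation}\label{conj}
NM-MN\in\Fa(V')\quad\text{and}\quad NMN\in\Fa(V')\qquad\text{for all }M\in\Fa(V').
\end{equation}

\begin{lem}\label{line}
If some parabolic $V$ has $\dim\Fa(V)>\dim V$, then there is a parabolic line.
\end{lem}

\begin{proof}
We first show that, for $0\neq\eta\in W$, the stabilizer $\Delta_\eta$ has Zariski dense image in $\SL(W/F\eta)$. The $g\in\SL(W\otimes\bar F)$ with $g\Fa(V)g^{-1}\eta=gV$ form a non-empty open set, stable under left multiplication by the stabilizer of $\eta$. Over this set the spaces
\[
\mathfrak s_g=\{N\in g\Fa(V)g^{-1}:N\eta=0\}
\]
form a vector bundle of positive rank. The Zariski closure of $\Delta_\eta$ contains $1+\mathfrak s_g$ for $g\in\Delta$, hence for all $g$. These groups generate a normal subgroup of the stabilizer of $\eta$. They act non-trivially on $W/F\eta$, because $\eta\notin gV$. This gives the density.

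Now $\Fa(F\eta)\subset(W/F\eta)^*$ is stable under $\Delta_\eta$. So if it is non-zero, then $F\eta$ is parabolic. Suppose that $\Fa(F\eta)=0$ for all $\eta$, so that $\dim V\geq2$. Fix $0\neq\eta\in V$. Then $\Fa(V)$ injects into $\Hom(W/V,V/F\eta)$. So the hypothesis of the lemma holds for $V/F\eta$ and the image of $\Delta_\eta$.

By induction on the dimension, $W/F\eta$ has a parabolic line, which we may move outside $V/F\eta$. Lifting a transvection along this line, we find $\gamma\in\Delta_\eta$ such that $V'=\gamma V$ meets $V$ in a hyperplane of $V$ containing $\eta$.

Choose $\xi'\in V'\smallsetminus V$ and $N\in\Fa(V)$ with $N\xi'=\eta$. Then $NV'=F\eta$. By (\ref{conj}), $NMN\in\Fa(F\eta)=0$ for all $M\in\Fa(V')$. This forces $NW\subset V'$, since otherwise some $M$ sends a vector of $NW$ to $\xi'$. So $MN=0$, and (\ref{conj}) gives $NM\in\Fa(F\eta)=0$. This fails when $\xi'$ lies in the image of $M$.
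\end{proof}

\subsection{Proof of Theorem \ref{arith}}
We return to the monodromy group, acting on $W=\Fd^r\otimes F$.

Suppose first that there is a parabolic line. Take a basis of $W$ on its translates. In this basis $\Delta$ contains the elementary matrices $1+aE_{ij}$, for $a$ in a subgroup $H\subset A$ of finite index. Taking commutators, we may let $a$ run over the group $H'$ generated by $H\cdot H$. For a character $\omega:A/H'\to\BF_p$, the bilinear form $\omega(ab)$ has finite rank. Its kernel is therefore a non-zero ideal, on which $\omega$ vanishes. As $A/H'$ is finite, $H'$ contains a non-zero ideal $\mathfrak c$.

By \cite{Tits}, the elementary matrices with entries in $\mathfrak c$ generate a group containing the relative elementary group of level $\mathfrak c^2$. By \cite{BMS}, the latter is $\Gamma_r(\mathfrak c^2)$. This gives the theorem, and the same argument applies in the dual space.

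By Lemma \ref{line} and its dual, it remains to rule out the case where
\[
\dim\Fa(V)=\dim V=r/2\qquad\text{for every parabolic }V.
\]
Assume this. Then each non-zero $N\in\Fa(V)$ is an isomorphism $W/V\to V$. Fix $\CN_e$ and $V_e$ as in Section \ref{sec:cusp} for each cusp $e$, and call the $\gamma V_e$ \emph{cuspidal} subspaces. By Proposition \ref{local} they are parabolic, and $\Fa(V_e)$ is the transpose of the corresponding $\Fu$.

\emph{Step 1: distinct parabolic subspaces meet in $0$.} Take distinct $V,V'$ with $V_0=V\cap V'$ of maximal dimension, and suppose that $0\neq\eta\in V_0$. Choose $\xi'\in V'\smallsetminus V$ and $N\in\Fa(V)$ with $N\xi'=\eta$. Then $(1+aN)V'$ contains $V_0+F\xi'$, so it equals $V'$ by maximality whenever $1+aN\in\Delta$. Thus $NV'\subset V_0$. By (\ref{conj}), $NMN$ is a non-invertible element of $\Fa(V')$, so it vanishes for all $M\in\Fa(V')$. As before, this contradicts $NW=V\not\subset V'$.

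\emph{Step 2: the stabilizer of $V_e$ acts on $V_e$ through a finite group.} The non-zero elements of $\Fu$ are invertible, and $\Fu$ is stable under $\End_{F'}(T_F)$. So $T_F$ and $\Fu$ are one-dimensional over $F'$. The quotients $NN'^{-1}$ of elements of $\Fa(V_e)$ therefore form a maximal subfield of $\End(V_e)$ isomorphic to $F'$, which the stabilizer normalizes. So a subgroup of finite index acts by units of an order of $F'$. These are finite in number.

\emph{Step 3: a maximum principle.} Let $0\neq\xi\in\Fd^r$ and $\epsilon>0$. Consider the points $b$ with $P_\xi(b)\geq\epsilon$ which lie in no region $\gamma\CN_e$ with $\xi\in\gamma V_e$. By (\ref{Pcusp}) they have the form $\gamma b'$, with $b'$ in a fixed compact set. Then $|\gamma^{-1}\xi|$ is bounded, by Lemma \ref{fourier}. So these points lie in a compact set modulo $\Delta_\xi$.

If $\xi$ lay in no cuspidal subspace, $P_\xi$ would attain its maximum, and so be constant \cite[\S3.1]{Thu}. This contradicts (\ref{Pcusp}). Hence the cuspidal subspaces cover $W$.

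Now take non-zero $\xi,\xi'\in V_e\cap\Fd^r$, and consider the harmonic function
\[
|\xi|^rP_\xi-c\,|\xi'|^rP_{\xi'}.
\]
If $\xi\in\gamma V_{e'}$, then $\gamma V_{e'}=V_e$ by Step 1, and there are finitely many possibilities for $\gamma|_{V_{e'}}$ by Step 2. By (\ref{Pcusp}), the function is negative on all such regions $\gamma\CN_{e'}$, for some $c$ independent of $\xi,\xi'$. By Steps 1 and 2 it is invariant under a subgroup of finite index of $\Delta_\xi$. So if it were positive somewhere, it would attain its maximum, which is impossible. Exchanging $\xi$ and $\xi'$, we conclude that
\begin{equation}\label{round}
\|\xi\|_b/|\xi|\asymp\|\xi'\|_b/|\xi'|\qquad\text{for all }b\in\tY.
\end{equation}
Since $\|\gamma\xi\|_b=\|\xi\|_{\gamma^{-1}b}$ and $|\cdot|\asymp\|\cdot\|_{b_0}$, this holds uniformly for $\xi,\xi'$ in any one cuspidal subspace.

\emph{Step 4: a bounded function.} Fix $V=V_e$ and $0\neq N\in\Fa(V)$. Let $V'\neq V$ be cuspidal. Apply (\ref{round}) on $V'$ at $b=(1+aN)^{-1}b_0$, and let $|a|\to\infty$. This shows that the isomorphism $V'\to W/V$ preserves ratios of standard norms, up to a factor independent of $V'$.

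Given $b$ and non-zero $\bar\xi,\bar\xi'\in W/V$, choose a lift $\xi\in W$ of $\bar\xi$ which realizes the quotient norm $\|\bar\xi\|_b$. It lies in a cuspidal subspace $V'$. Lift $\bar\xi'$ to $\xi'\in V'$. Then
\[
\|\bar\xi'\|_b\leq\|\xi'\|_b\ll\|\xi\|_b\,|\xi'|/|\xi|\ll\|\bar\xi\|_b\,|\bar\xi'|/|\bar\xi| .
\]
By duality, $\|y_1\|_b/\|y_2\|_b$ is bounded on $\tY$ for any fixed non-zero $y_1,y_2\in T$. As $d=r/2\geq2$, we may take them independent. So $f=z_{y_1}/z_{y_2}$ is bounded. It is not constant, since the $\BC$-linear relations among the periods form a proper $\Delta$-stable subspace of $\BC^r$, which must be zero.

\emph{Step 5: the contradiction.} Give the non-classical points of $\tY$ their path metric. At $b$, the covering $\tY\to Y^\an$ multiplies lengths by at most the order of the stabilizer of $b$. This order is bounded above compact subsets of $Y^\an$. For $b\in\CN_{e'}$, an element of the stabilizer is an isometry of $\|\cdot\|_b$, so it has size $\ll\sigma(b)$ by Lemma \ref{shape}. Since $\dim\Fu=d$, the order is $\ll\sigma(b)^d=-\log|\varpi(b)|$.

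Thus $\log\sigma$ is Lipschitz near the cusps. A path of finite length in $\tY$ therefore projects to a path of finite length in a compact part of $Y^\an$, and so it has a limit. The map $f:\tY\to\mathbb A^{1,\an}$ is surjective on tangent directions and does not shorten paths. So the whole ray from $f(b_0)$ to $\infty$ can be lifted to $\tY$. This contradicts the boundedness of $f$. \qed

\section{Height estimates}\label{sec:proof}

\subsection{Proof of Theorem \ref{main}, Part 1}
Let $r\geq3$, and fix a proper ideal $\Fn$ as in Theorem \ref{arith}. We use two facts about congruence subgroups.
\begin{itemize}
\item The group $\Gamma_r(\Fn)$ is finitely generated, and each element $\gamma$ has word length $\ll1+\log|\gamma|$, by Lubotzky, Mozes and Raghunathan \cite{LMR}.
\item There are a finite symmetric set $S\subset\Gamma_{r-1}(\Fn)$ and $\theta<1$ such that, in every unitary representation of a congruence quotient, the average over $S$ has norm at most $\theta$ on the orthogonal complement of the invariants. For $r\geq4$ this follows from property (T). For $r=3$ it is property $(\tau)$, which holds because the non-constant spectrum of $L^2(\Gamma_2(\Fm)\backslash\SL_2(\Finf))$ is tempered for all $\Fm$ \cite{Dr2}. See \cite[Ch.~3--4]{Lub}.
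\end{itemize}

Let $\alpha$ be non-torsion. In this subsection $D$ denotes the number of its conjugates, which is at most its degree. Put $X=\log D+c_0$, and suppose that
\[
\hh(\alpha)\leq X^{-\kappa}/D .
\]
We seek a contradiction when $\kappa$ and $c_0$ are large. Implied constants depend on neither of them.

Let $R_0=(XD)^{1/r}$. Let $\mu$ be the part of $\mu_\alpha$ coming from the conjugates $x$ with $|x-e_{b_0}(\beta(x))|\leq X^{-4}/R_0$. By Lemma \ref{fourier}, the discarded mass is at most $X^{O(1)-\kappa}$. Write $\gamma\in\Gamma_r(\Fn)$ as a short word, apply Lemma \ref{invariance} to its letters, and use (\ref{push}). We get
\begin{equation}\label{inv}
\|\gamma\mu-\mu\|_R\leq X^{O(1)-\kappa}\qquad\text{whenever } |\gamma|\leq X^{O(1)}\text{ and }R\leq X^{O(1)}R_0 .
\end{equation}

By the Chebotarev theorem and Lemma \ref{drop}, there are $\lceil X^2\rceil$ distinct non-exceptional primes with generators $\ell\equiv1\pmod\Fn$ of size $|\ell|\asymp X^3$. Let $\nu$ be the average of the measures $\ell\mu$. Write $\Col$ for the sum of the squared masses of the $R_0$-cells. If $x$ contributes to $\mu$, then $\phi_\ell(x)$ lies within $O(1/R_0)$ of $e_{b_0}(\ell\beta(x))$. The sets of conjugates of the $\phi_\ell(\alpha)$ are disjoint, and each has $D$ elements. So Lemma \ref{pairs} gives
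\begin{equation}\label{col}
\Col(\mu)\ll X/D,\qquad\Col(\ell\mu)\ll X/D,\qquad\Col(\nu)\ll1/(XD).
\end{equation}
By Parseval's identity, the mean of $|\hat\mu|^2$ over any finite group $\CB\supset\CB_{R_0}$ of frequencies is at most $\Col(\mu)$. The same holds for $\ell\mu$.

\begin{prop}\label{diagonal}
Let $\ell$ be one of these primes and $R=|\ell|^2R_0$. Let $\delta$ be a diagonal matrix with one entry $\ell$ and all others $1$. Then $\|\delta\mu-\mu\|_R\ll1/X$.
\end{prop}

\begin{proof}
By symmetry, assume that $\ell$ is the second entry. It suffices to bound $(\delta\mu-\mu)(C)$ when $C$ is a union of at most $D$ cells of level $R$. For $\xi\in\CB_R$, let $c(\xi)$ be the sum of the values of $\chi(\xi\cdot y)$ on these cells. Writing $\BE$ for the mean over $\CB_R$, put $\langle\Psi\rangle=\BE(\Psi\bar c)$. Then $\langle\hat\mu'\rangle=\mu'(C)$ for every signed measure $\mu'$, and
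\begin{equation}\label{two}
|\langle\Psi\rangle|^2\leq D\,\BE|\Psi|^2,\qquad
|\langle1_{\CB}\,\hat\mu'\rangle|\leq\|\mu'\|_R\quad\text{for every subgroup }\CB\subset\CB_R .
\end{equation}
The second bound holds because $1_\CB$ is the Fourier transform of a probability measure. Call $\Psi$ \emph{negligible} if $\BE|\Psi|^2\ll X/(|\ell|D)$. Then $\langle\Psi\rangle\ll1/X$. We must compare $\langle\hat\mu\circ\delta_0\rangle$ for $\delta_0=1$ and $\delta_0=\delta$.

Write $\xi=(\xi_1,\xi')$. The part of $\hat\mu\circ\delta_0$ with $|\xi_1|\leq R_0$ is negligible by (\ref{col}). Indeed, there $\delta_0\xi$ lies in the box with sides $R_0,|\ell|R,R,\ldots,R$, which has $\ll\#\CB_R/|\ell|$ elements. From now on all functions are restricted to $R_0<|\xi_1|\leq R$.

Let $\CB^+=\{\xi\in\Fd^r:|\xi_1|\leq R,\ |\xi'|\leq|\ell|R\}$. For fixed $\xi_1$, the vectors with $|\xi'|\leq c_1R$ are equidistributed in $(\Fd/\Fn\xi_1)^{r-1}$ as soon as $c_1$ exceeds a constant. So for a non-negative function which is periodic in $\xi'$ modulo $\Fn\xi_1$, the mean over $\CB_R$ is $\ll$ the mean over $\CB^+$. We define three periodic functions:
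\begin{itemize}
\item $\Phi_0(\xi)$ is the average of $\hat\mu(\xi_1,\eta)$ over $(\xi_1,\eta)\in\CB^+$ with $\eta\equiv\xi'\pmod{\Fn\xi_1}$;
\item $\Phi_1(\xi)$ is the average of $\Phi_0(\xi_1,g\xi')$ over the words $g$ of length $j$ in $S$, where $j$ is least with $\theta^j\leq1/|\ell|$;
\item $\Phi(\xi)$ is the average of $\Phi_0(\xi_1,\cdot)$ over the $\Gamma_{r-1}(\Fn)$-orbit of $\xi'$ modulo $\Fn\xi_1$.
\end{itemize}

\emph{From $\hat\mu$ to $\Phi_1$.} For a word $g$ and $m\in\Fn^{\oplus(r-1)}$, let $\gamma_{g,m}\in\Gamma_r(\Fn)$ be the transpose of $(\xi_1,\xi')\mapsto(\xi_1,g\xi'+\xi_1m)$. Then $(\Phi_1-\hat\mu)(\delta_0\xi)$ is the average over $g$ of
\[
\frac1{n(\xi_1)}\sum_m1_{\CB^+}\big(\gamma_{g,m}^{\mathrm T}\delta_0\xi\big)\,
\big(\delta_0(\gamma_{g,m}\mu-\mu)\big)^{\wedge}(\xi),
\]
where the number $n(\xi_1)\geq1$ of contributing $m$ depends only on $|\xi_1|$. Here $|g|$ and $|m|$ are at most $X^{O(1)}$. Each indicator is that of a subgroup of $\CB_R$. Each of the $O(\log X)$ level sets of $|\xi_1|$ is a difference of two subgroups. So (\ref{two}), (\ref{push}) and (\ref{inv}) give
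\[
|\langle(\Phi_1-\hat\mu)\circ\delta_0\rangle|\leq X^{O(1)-\kappa}\leq1/X .
\]

\emph{From $\Phi_1$ to $\Phi$.} By the spectral gap, the mean of $|\Phi_1-\Phi|^2$ over $\CB^+$ is at most $|\ell|^{-2}\Col(\mu)$. The map $\delta_0$ is at most $|\ell|$-to-one on residue classes. So $(\Phi_1-\Phi)\circ\delta_0$ is negligible.

\emph{Invariance of $\Phi$.} By strong approximation, the orbit of $\xi'$ modulo $\Fn\xi_1$ is a product of local orbits. At a prime other than $\ell$, the matrix $\delta$ is invertible and congruent to $1$ modulo $\Fn$. As $r-1\geq2$, its determinant can be corrected by a matrix congruent to $1$ modulo $\Fn$ which fixes $\xi'$. So $\delta$ preserves this local orbit. At $\ell$, the orbit is determined by
\[
i(\xi)=\min\{\ord_\ell(\xi_1),\ldots,\ord_\ell(\xi_r)\},
\]
where orders are taken relative to $\Fd$. Hence $\Phi(\delta\xi)=\Phi(\xi)$ outside the set $\CE$ on which this minimum is attained only by $\xi_2$. On $\CE$ we have $i(\delta\xi)=i(\xi)+1$.

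Fix $\xi_1$ and let $\xi'$ be a uniform residue class. For $i\leq\ord_\ell(\xi_1)$, the event $i(\xi)=i$ has probability $\asymp|\ell|^{-(r-1)i}$. Its intersection with $\CE$ has probability at most $|\ell|^{-(r-1)i-(r-2)}$, and is empty for $i=\ord_\ell(\xi_1)$. These events are independent of the part of $\xi'$ prime to $\ell$. Writing $\BE^+$ for the mean over $\CB^+$, we deduce
\begin{align*}
\BE^+\big(1_\CE|\Phi|^2\big)&\ll|\ell|^{2-r}\,\BE^+|\Phi|^2\leq|\ell|^{2-r}\Col(\mu),\\
\BE^+\big(1_\CE|\Phi\circ\delta|^2\big)&\ll|\ell|\,\BE^+\big(1_{\ell\Fd^r}|\Phi|^2\big)
\leq|\ell|\,\BE^+\big(1_{\ell\Fd^r}|\hat\mu|^2\big)\ll|\ell|^{1-r}\Col(\ell\mu).
\end{align*}
We have used Jensen's inequality, noting that $\ell\Fd^r$ is a union of orbits. By (\ref{col}), $\Phi\circ\delta-\Phi$ is negligible. The proposition follows.
\end{proof}

The scalar $\ell$ is the product of the $r$ matrices $\delta$, and the partial products have norm at most $|\ell|$. By (\ref{push}) and Proposition \ref{diagonal}, $\|\ell\mu-\mu\|_{R_0}\ll1/X$ for each of our primes. So $\nu$ gives mass at least $1/2$ to the $R_0$-cells meeting the support of $\mu$, of which there are at most $D$. Hence $\Col(\nu)\geq1/(4D)$. For large $c_0$ this contradicts (\ref{col}). \qed

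\subsection{Proof of Theorem \ref{main}, Part 2}
Let $r=2$. Choose a regular affine open subset $\operatorname{Spec}R\subset\CX$ over which $\phi$ is a Drinfeld module with level structure. If $\alpha$ is not integral over $R$, then $\hh(\alpha)\geq1/D$. So assume that it is integral. Write $D=D_sD_i$ for its separable and inseparable degrees.

As $\phi$ has transcendental moduli, $\operatorname{Spec}R$ dominates a component of the Drinfeld modular curve over $A$. Modulo any large prime $\ell$, its image therefore contains all but a bounded number of points of a geometric component. The number of supersingular points on such a component tends to infinity with $|\ell|$, and they have bounded degree over $A/\ell$ \cite{Gek}. So, for every large principal prime $\ell$, there is a maximal ideal $\Fm\subset R$ of bounded degree over $A/\ell$, modulo which $\phi_\ell$ is a monomial. Its leading coefficient lies in a fixed finite field, since $\phi_\ell$ commutes with the monic polynomial $\phi_t$. Hence a bounded power $a$ of $\ell$ satisfies
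\[
\phi_a(x)\equiv x^Q\pmod\Fm,\qquad\text{where }Q=|a|^2\text{ is a power of }\#R/\Fm .
\]
By Lemma \ref{drop} we may take $\ell$ non-exceptional, with $|\ell|\ll(\log3D)^2$.

Let $Z_j$ be the set of the $D_s$ conjugates of $\phi_{a^j}(\alpha)$, and let $f_j\in R^{1/D_i}[x]$ be the monic polynomial with these roots. The coefficients of $f_{j+1}$ are the $Q$-th powers of those of $f_j$, plus polynomials in them with coefficients in $\Fm$. These polynomials do not depend on $j$. So $\epsilon_j=\ord_\Fm(f_{j+1}-f_j)$ satisfies
\[
\epsilon_0\geq1/D_i,\qquad\epsilon_{j+1}\geq\min(Q\epsilon_j,\epsilon_j+1).
\]
Let $j_0$ be least with $Q^{j_0}\geq D_i$. Then $\epsilon_j\geq n$ for $j\geq j_0+n$.

Let $Z$ be the union of the $Z_j$ for $j_0+n\leq j<j_0+2n$. These sets are disjoint, as their heights differ. The resultant of any two of the corresponding $f_j$ has order at least $nD_s$ at $\Fm$. So $\prod_{x\neq y\in Z}(x-y)$ has order at least $n^2(n-1)D_s$. The multiplicity of a divisor at a regular point is at most its degree. Lemma \ref{energy}, applied to the places which meet $\operatorname{Spec}R$, now gives
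\[
n^2(n-1)D_s\leq2n^2D_s^2\,Q^{j_0+2n}\,\hh(\alpha)+O\big(nD_s\log(nD_s)\big).
\]
Take $n=\lceil c_2\sqrt{\log3D}\,\rceil$ with $c_2$ large. Since $Q^{j_0}\leq QD_i$, we obtain $\hh(\alpha)\geq D^{-1}Q^{-2n-1}$. As $Q\ll(\log3D)^{O(1)}$, this is the required bound. \qed

\end{document}
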